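# The associated variety of a quasi-lisse or affine vertex algebra is the variety of its Zhu algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arakawa conjectured that the associated variety of a simple, finitely strongly generated vertex operator algebra is the spectrum of the associated graded of its Zhu algebra. We prove this for all quasi-lisse conformal vertex algebras and for all affine vertex algebras of noncritical level, without assuming simplicity. Consequently every rational quasi-lisse vertex operator algebra is $C_2$-cofinite. The proof shows that the half-lattice vertex algebra of Berman, Dong and Tan is, up to a $C_2$-cofinite factor, the formal local model at every symplectic point of the associated variety.

## 1. Introduction

Vertex algebras are complex and purely even, and $\partial$ is the translation operator. Put $C_2(V)=\operatorname{span}\{a_{(-2)}b\}$ and $R_V=V/C_2(V)$. In this paper, *conformal* means that $V=\bigoplus_{\Delta\in\frac12\mathbb Z_{\ge0}}V_\Delta$ is graded by the operator $L_0$ of a conformal vector and that the Poisson algebra $R_V$ is finitely generated.

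The *associated variety* is the reduced variety $X_V=\operatorname{Specm}R_V$. One calls $V$ *quasi-lisse* if $X_V$ has finitely many symplectic leaves [AK].

The *Zhu algebra* is $A(V)=V/O(V)$, where $O(V)$ is spanned by the vectors $\operatorname{Res}_z z^{-2}(1+z)^{\Delta_a}Y(a,z)b$ [Z]. If half-integral weights occur, this is the Ramond-twisted Zhu algebra [DK]. Filtering by weight gives a surjection of graded algebras
$$\eta_V:R_V\to\operatorname{gr}A(V)$$
[ALY]. Thus $X_V^A:=\operatorname{Specm}\operatorname{gr}A(V)$ is a closed subvariety of $X_V$. The map $\eta_V$ need not be injective, as $L_1(E_8)$ shows.

**Arakawa's conjecture** [A1]. *If $V$ is simple, then $X_V^A=X_V$.*

For simple finitely strongly generated algebras, this implies Zhu's conjecture [Z] that rational vertex operator algebras are $C_2$-cofinite.

### Previous results

The conjecture is immediate for $C_2$-cofinite algebras of CFT type. Arakawa, Lam and Yamada showed that $\eta_V$ is bijective if $V$ has a PBW basis [ALY]. Song and Zeng extended this to classically free algebras and deduced Zhu's conjecture for them [SZ]. Sun and Yang proved Zhu's conjecture for certain algebras generated in weight one or two [SY].

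Arakawa proved his conjecture for simple affine vertex algebras of admissible level [A1]. To my knowledge, beyond these results it was known only in explicitly computed families.

### New results

Call $x\in X_V$ a *symplectic point* if $X_V$ is smooth at $x$ and the Poisson bivector is nondegenerate there. If $V$ is quasi-lisse, the symplectic points are dense.

**Theorem A.** *Let $V$ be conformal. Every symplectic point of $X_V$ lies in $X_V^A$. In particular, if $V$ is quasi-lisse, then $X_V^A=X_V$; equivalently, $\ker\eta_V$ is nilpotent.*

**Theorem B.** *Let $\mathfrak g$ be a simple Lie algebra, let $k\ne-h^\vee$, and let $V$ be any nonzero quotient of $V^k(\mathfrak g)$, quasi-lisse or not. Then $X_V^A=X_V$. The same holds for all Drinfeld–Sokolov reductions $H_f^0(V)$.*

**Corollary C.** *For a quasi-lisse conformal vertex algebra $V$, the following are equivalent:*

1. *$V$ is $C_2$-cofinite;*
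2. *$A(V)$ is finite-dimensional;*
3. *$A(V)$ has at most countably many simple modules.*

*In particular, every rational quasi-lisse vertex operator algebra is $C_2$-cofinite.*

Theorem A rests on a structure theorem. Call a vertex algebra $B=\bigoplus_{\nu\in\frac1m\mathbb Z}B_\nu$ *grading-restricted* if $(B_\nu)_{(n)}B_{\nu'}\subset B_{\nu+\nu'-n-1}$, all $B_\nu$ are finite-dimensional, and $B_\nu=0$ for $\nu\ll0$. No conformal vector is required. The products extend to $B^\wedge=\prod_\nu B_\nu$.

Let $S_r$ be the $\beta\gamma$ system on $2r$ generators of weight $\frac12$. Section 3 defines a completion $\widehat V_x$ of $V$ at each $x\in X_V$.

**Theorem D.** *Let $V$ be conformal, and let $x$ be a symplectic point at which $X_V$ has dimension $2r$. There are a nonzero grading-restricted $C_2$-cofinite vertex algebra $W$ and a topological isomorphism*
$$\widehat V_x\cong(S_r\otimes W)^\wedge$$
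*preserving the vacuum and all products. If $V$ is simple, then $V$ embeds in $(S_r\otimes W)^\wedge$.*

This is a formal version of the free field realizations proposed by Beem, Meneghelli and Rastelli [BMR].

I do not prove Arakawa's conjecture for every simple $V$. Outside Theorem B, the components of $X_V$ without symplectic points remain untreated.

### Method

Berman, Dong and Tan [BDT] study the half-lattice algebra $\Pi_r$ by factoring modules as a Fock space tensored with a vacuum space. They find that $A(\Pi_r)$ is the full algebra of differential operators on $(\mathbb C^\times)^r$. So the conjecture holds for $\Pi_r$, with variety $T^*(\mathbb C^\times)^r$.

We carry out the same factorization near an arbitrary symplectic point, using the $\beta\gamma$ fields of $\Pi_r$. Adamović's inverse reduction [Ad] and Losev's formal Darboux decomposition for associative algebras [L] are precedents. The free factor is handled by [BDT], and the vacuum space $W$ by a limit of trace identities.

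## 2. Free fields and cylinder functionals

Let $F$ be a tensor product of a $\beta\gamma$ system and a nondegenerate Heisenberg vertex algebra. It is a polynomial ring on which creation operators act by multiplication and annihilation operators act by differentiation.

We use the formal Stone–von Neumann theorem ([FLM, §1.7]; compare [BDT, §5]). Suppose these operators act on a space $M$, and each vector is killed by all but finitely many monomials in the annihilation operators. Then $M\cong F\otimes\Omega(M)$, where the *vacuum space* $\Omega(M)$ is the joint kernel of the annihilation operators.

**Lemma 2.1.**

(a) *Let $B$ be grading-restricted. Suppose $y_1,\dots,y_{2r}\in B_{1/2}$ satisfy $[y_i{}_\lambda y_j]=\omega_{ij}\mathbf 1$, with $(\omega_{ij})$ invertible. Then $B\cong S_r\otimes\Omega(B)$ as graded vertex algebras.*

(b) *For any vertex algebra $B'$, every ideal of $F\otimes B'$ has the form $F\otimes I'$, with $I'$ an ideal of $B'$.*

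*Proof.* (a) For $n\ge0$, the operator $y_{i(n)}$ lowers weight by $n+\frac12$, so the theorem applies. The vacuum space is the commutant of the $y_i$. Hence the multiplication map is a homomorphism of vertex algebras.

(b) Apply the theorem to the ideal. ∎

Put $\zeta(z)=1/(e^z-1)$ and
$$K(z)=-\zeta'(z)=\frac{e^z}{(e^z-1)^2}=\sum_{n\ge-2}K_nz^n,\qquad K_{-2}=1 .$$
For any vertex algebra $B$, let $\widetilde O(B)$ be the span of the vectors
$$a\circ b=\operatorname{Res}_zK(z)Y(a,z)b .$$
This is Huang's grading-free form of Zhu's construction [H]. A *cylinder functional* is a linear functional on $B$ that kills $\widetilde O(B)$.

For conformal $V$, put $Y[a,z]=Y(e^{zL_0}a,e^z-1)$. There is an operator $\rho=\exp(\sum_{n\ge1}c_nL_n)$ with $\rho\,Y(a,z)b=Y[\rho a,z]\rho b$ ([Z, §4.2], [FB, §6.5]). This formula integrates the commutators $[L_n,Y(a,z)]$ and does not require integral weights. Substituting $z\mapsto e^z-1$ in the definition of $O(V)$ gives
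$$O(V)=\rho\,\widetilde O(V).\tag{2.1}$$
Note that $\rho\mathbf 1=\mathbf 1$ and that $\rho-1$ strictly lowers weight.

**Lemma 2.2.** *A functional $\psi$ is a cylinder functional if and only if $\psi(Y(a,z)b)\in\mathbb C[\zeta]$ for all $a,b$. Hence a tensor product of cylinder functionals is a cylinder functional.*

*Proof.* Sufficiency holds because $\operatorname{Res}_z\zeta'P(\zeta)=0$ for every polynomial $P$.

Conversely, choose $P$ so that $g=\psi(Y(a,z)b)-P(\zeta)$ lies in $z\mathbb C[[z]]$. The ring $\mathbb C[\zeta]$ is closed under differentiation, since $\zeta'=-\zeta-\zeta^2$. Replacing $a$ by $\partial^ja$ therefore gives $\operatorname{Res}_zKg^{(j)}=0$ for all $j\ge0$. If $g\ne0$ had order $l\ge1$, this would fail for $j=l-1$. ∎

**Lemma 2.3.** *$S_r$ has a nonzero cylinder functional.*

*Proof.* Take the half-lattice algebra $\Pi_r$ with $(c_i,d_j)=\delta_{ij}$. By [BDT, Proposition 6.1], $A(\Pi_r)$ is the algebra of differential operators on $(\mathbb C^\times)^r$, so $\mathbf 1\notin O(\Pi_r)$. By (2.1), $\Pi_r$ has a cylinder functional taking the value $1$ on $\mathbf 1$. Restrict it to the $\beta\gamma$ system generated by $e^{c_i}$ and $(d_i+\frac12c_i)(-1)e^{-c_i}$ [FMS]. Being a cylinder functional does not depend on the grading. ∎

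## 3. Completion at a point

Let $V$ be conformal and let $x\in X_V$. Write $\bar{\mathfrak m}\subset R_V$ for the maximal ideal of $x$ and $\mathfrak m\subset V$ for its preimage. Then $V=\mathbb C\mathbf 1\oplus\mathfrak m$. Put $\mathfrak t=\bar{\mathfrak m}/\bar{\mathfrak m}^2$.

For $0<\epsilon\le\frac12$, assign the degree $\sum_i(n_i+\epsilon)$ to a monomial
$$a^1_{(-n_1-1)}\cdots a^s_{(-n_s-1)}\mathbf 1,\qquad a^i\in\mathfrak m,\quad n_i\ge0 .$$
Let $\mathcal F_\epsilon^d$ be the span of the monomials of degree at least $d$. Thus $\mathcal F^d_\epsilon=V$ for $d\le0$, $\mathcal F_\epsilon^\epsilon=\mathfrak m$, and $C_2(V)\subset\mathcal F_\epsilon^{1+\epsilon}$.

**Lemma 3.1.** *We have*
$$(\mathcal F_\epsilon^c)_{(n)}\mathcal F_\epsilon^d\subset\mathcal F_\epsilon^{c+d-n-1}.\tag{3.1}$$
*The vertex algebra $\operatorname{gr}_\epsilon V$ is strongly generated by its degree $\epsilon$ part, which is $\mathfrak t$. It is commutative if $\epsilon<\frac12$.*

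*Proof.* We omit the subscript $\epsilon$. We claim that for $a\in\mathfrak m$ and a monomial $v$ of degree $d$,
$$a_{(n)}v\in\mathcal F^{d+\epsilon-n-1}\quad(n\in\mathbb Z),\qquad a_{(n)}v\in\mathcal F^{d-\epsilon-n}\quad(n\ge0).\tag{3.2}$$
The first statement is clear for $n<0$, and for $n\ge0$ it follows from the second.

We prove the second by induction on the length of $v$; it is clear for $v=\mathbf 1$. Write $v=b_{(l)}v'$, where $v'$ has degree $d'=d-\epsilon+l+1$. By induction, $u_{(j)}v'\in\mathcal F^{d'-j-1}$ for all $u\in V$ and $j\in\mathbb Z$. Hence every term on the right of
$$a_{(n)}v=b_{(l)}a_{(n)}v'+\sum_{j\ge0}\binom nj(a_{(j)}b)_{(l+n-j)}v'$$
lies in $\mathcal F^{d'-l-n-1}=\mathcal F^{d-\epsilon-n}$. This proves (3.2).

Now (3.1) follows by induction on the length of the left monomial, using
$$(a_{(l)}u)_{(n)}=\sum_{j\ge0}(-1)^j\binom lj\left(a_{(l-j)}u_{(n+j)}-(-1)^lu_{(l+n-j)}a_{(j)}\right).$$

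The monomials of degree greater than $\epsilon$ span the preimage of $\bar{\mathfrak m}^2$, so the degree $\epsilon$ part is $\mathfrak t$. It strongly generates by definition of the filtration. If $\epsilon<\frac12$, the second statement of (3.2) shows that $\mathfrak t$ is central in $\operatorname{gr}_\epsilon V$. ∎

Write $\mathcal F^d=\mathcal F^d_{1/2}$. Each $V/\mathcal F^d$ is finite-dimensional. For $d\in\frac12\mathbb Z_{\ge0}$, the image of $\mathcal F^d$ in $R_V$ is $\bar{\mathfrak m}^{2d}$.

Since $\mathcal F_\epsilon^d\subset\mathcal F^d\subset\mathcal F_\epsilon^{2\epsilon d}$, all values of $\epsilon$ give the same topology. Define
$$\widehat V_x=\varprojlim_d V/\mathcal F^d .$$
By (3.1), all products extend continuously to $\widehat V_x$. The kernel of $V\to\widehat V_x$ is a proper ideal, so it vanishes if $V$ is simple.

In $\widehat V_x$, the product $a_{(n)}b$ need not vanish for large $n$. We will find a dense subspace on which it does.

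## 4. Proof of Theorem D

Let $x$ be a symplectic point. Let $\mathfrak n\subset\mathfrak t$ be the image of the nilradical of $R_V$. Then $\mathfrak t/\mathfrak n=T_x^*X_V$ carries the symplectic form $\omega(f,g)=\{f,g\}(x)$. We use repeatedly that, in characteristic zero, a derivation of a commutative algebra preserves the nilradical.

### Step 1. A scaling operator that fixes $x$

For $h\in V$, the operator $D=L_0-h_{(0)}$ kills $\mathbf 1$ and satisfies
$$D(a_{(n)}b)=(Da)_{(n)}b+a_{(n)}Db-(n+1)a_{(n)}b .\tag{4.1}$$
It induces a derivation of $R_V$, and hence a vector field on $X_V$.

Since $\omega$ is nondegenerate, we can choose $h$ so that this vector field vanishes at $x$. Let $D_x$ be its linearization on $T_x^*X_V$. Evaluating (4.1) at $x$, with $n=0$, gives
$$\omega(D_xf,g)+\omega(f,D_xg)=\omega(f,g).$$
Thus $D_x-\frac12\in\mathfrak{sp}(T^*_xX_V)$.

Every element of this Lie algebra is the linearization of $\{h_2,\cdot\}$ for some $h_2\in\bar{\mathfrak m}^2$. After modifying $h$, we may therefore assume that $D_x=\frac12$. Since $D\mathfrak m\subset\mathfrak m$, the operator $D$ preserves every $\mathcal F^d_\epsilon$.

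### Step 2. A dense graded subalgebra

Fix a $\mathbb Q$-linear map $\sigma:\mathbb C\to\mathbb Q$ with $\sigma(1)=1$. Give a generalized $D$-eigenvector of eigenvalue $\alpha$ the *weight* $\sigma(\alpha)$.

Choose $e$ such that the $e$-th power of the nilradical of $R_V$ is zero, and take $\epsilon=1/(e+2)$. Then $\operatorname{gr}_\epsilon V$ is a commutative differential algebra generated by $\mathfrak t$.

If $u\in\mathfrak m$ has nilpotent image in $R_V$, then $u_{(-1)}^e\mathbf 1\in C_2(V)\subset\mathcal F_\epsilon^1$. As $e\epsilon<1$, the elements of $\mathfrak n$ are nilpotent in $\operatorname{gr}_\epsilon V$. So are all their derivatives.

Choose a basis of generalized eigenvectors of $\mathfrak n$. Complete it to a basis $\{u_i\}$ of $\mathfrak t$ by generalized eigenvectors of eigenvalue $\frac12$. By (4.1), weights add under multiplication and $\partial$ raises weight by one.

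The variables $\partial^lu_i$ thus have weights in some $\frac1m\mathbb Z$, with $m$ even, and these weights tend to infinity with $l$. The finitely many variables of nonpositive weight are nilpotent. Hence, for each $\nu$, only finitely many nonzero monomials have weight at most $\nu$.

It follows that the part of $V/\mathcal F^d$ of weight at most $\nu$ stabilizes as $d\to\infty$. Therefore
$$\widehat V_x=\prod_{\nu\in\frac1m\mathbb Z}U_\nu$$
with the product topology, where $\dim U_\nu<\infty$ and $U_\nu=0$ for $\nu\ll0$.

Put $U=\bigoplus_\nu U_\nu$. By (4.1), $(U_\nu)_{(n)}U_{\nu'}\subset U_{\nu+\nu'-n-1}$. In particular, $a_{(n)}b=0$ for $a,b\in U$ and $n\gg0$.

The vacuum axioms hold in $U$ by continuity. For the Borcherds identity with indices $n_1,n_2,n_3$, approximate the three arguments by elements of $V$ modulo the closure of $\mathcal F^d$. By (3.1), every term changes by an element of the closure of $\mathcal F^{d-n_1-n_2-n_3-2}$. The sums are finite both before and after approximation, so letting $d\to\infty$ proves the identity.

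Thus $U$ is a grading-restricted vertex algebra, and $U^\wedge=\widehat V_x$.

### Step 3. Darboux fields

From now on $\epsilon=\frac12$. Put $\mathcal F^dU=\ker(U\to V/\mathcal F^d)$. This subspace is graded by weight, and it meets any given $U_\nu$ trivially for large $d$. The vertex algebra
$$G=\operatorname{gr}U=\operatorname{gr}V=\bigoplus_dG^d$$
is graded by both degree and weight.

Choose $y_1,\dots,y_{2r}\in U_{1/2}\cap\mathcal F^{1/2}U$ lifting a basis of $\mathfrak t/\mathfrak n$, and put $\omega_{ij}=\omega(y_i,y_j)$. For $d=\frac12$ we have
$$y_{i(n)}y_j-\delta_{n,0}\,\omega_{ij}\mathbf 1\in\mathcal F^{d-n}U\qquad(n\ge0).\tag{4.2}$$
We show how to improve $d$ to $d+\frac12$. The argument is the homotopy formula of the variational Poincaré lemma; compare [BDK].

In $G$, the classes of the $y_i$ are $\beta\gamma$ fields. Lemma 2.1, applied with the degree grading, gives $G=S_r\otimes\Omega(G)$. Let $y^i$ be the dual basis of their span, so that $[y_i{}_\lambda y^j]=\delta_i^j$. Define operators on $G$ by
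$$\delta_i(\lambda)=[y_i{}_\lambda\,\cdot\,],\qquad N=\sum_{i}\sum_{n\ge0}y^i_{(-n-1)}y_{i(n)} .$$
The operator $N$ is the polynomial degree on $S_r$. It commutes with $\partial$, preserves both gradings, and has nonnegative integer eigenvalues. Each $\delta_i(\lambda)$ lowers it by one.

Assume (4.2). Let $c_{ij}^n\in G^{d-n}$ be the class of its left side, and put $c_{ij}(\lambda)=\sum_nc_{ij}^n\lambda^n/n!$. Skew-symmetry and the Jacobi identity in $U$ give
$$c_{jk}(\mu)=-c_{kj}(-\mu-\partial),\tag{4.3}$$
$$\delta_i(\lambda)c_{jk}(\mu)=\delta_j(\mu)c_{ik}(\lambda)-\delta_k(-\lambda-\mu-\partial)c_{ij}(\lambda).\tag{4.4}$$
As usual, the powers of $\partial$ are placed on the left.

For a tuple $f=(f_i)$ of polynomials $f_i(\lambda)=\sum_nf_{i,n}\lambda^n\in G[\lambda]$, set
$$\iota(f)=\sum_{i,n}n!\,y^i_{(-n-1)}f_{i,n}.$$
The commutation relations of the modes give
$$\partial\,\iota(f)=\iota((\lambda+\partial)f),\qquad
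\delta_j(\mu)\iota(f)=f_j(\mu)+\iota(\delta_j(\mu)f),\qquad
\iota\big((\delta_i(\lambda)g)_i\big)=Ng .$$
Put $w_k=\iota((c_{ik})_i)$. These three identities, together with (4.3) and (4.4), yield
$$
\begin{aligned}
[y_j{}_\mu w_k]+[w_j{}_\mu y_k]
&=\delta_j(\mu)w_k-\delta_k(-\mu-\partial)w_j\\
&=2c_{jk}(\mu)+\iota\Big(\big(\delta_j(\mu)c_{ik}(\lambda)-\delta_k(-\lambda-\mu-\partial)c_{ij}(\lambda)\big)_i\Big)\\
&=(N+2)c_{jk}(\mu).
\end{aligned}
$$
Hence $z_k=(N+1)^{-1}w_k$ satisfies
$$[y_j{}_\mu z_k]+[z_j{}_\mu y_k]=c_{jk}(\mu).$$

The element $z_k$ has degree $d+\frac12$ and weight $\frac12$. Lift it to $\tilde z_k\in U_{1/2}\cap\mathcal F^{d+1/2}U$, and replace $y_k$ by $y_k-\tilde z_k$. The quadratic error $\tilde z_{j(n)}\tilde z_k$ lies in $\mathcal F^{2d-n}U\subset\mathcal F^{d+1/2-n}U$. So (4.2) now holds for $d+\frac12$.

The left sides of (4.2) lie in the finite-dimensional space $\bigoplus_{n\ge0}U_{-n}$. They therefore vanish after finitely many steps. Lemma 2.1 then gives $U=S_r\otimes W$, where $W=\Omega(U)$ is nonzero and grading-restricted.

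### Step 4. The factor $W$ is $C_2$-cofinite

We have $R_W=U/J$, where $J=C_2(U)+\sum_iy_{i(-1)}U$. Both $U$ and the image of $V$ are dense in $\widehat V_x$. Hence
$$U/(J+\mathcal F^dU)\cong\widehat R/(\bar{\mathfrak m}^{2d},y_1,\dots,y_{2r}),$$
where $\widehat R$ is the completion of $R_V$ at $x$.

By Nakayama's lemma, the maximal ideal of $\widehat R$ is generated by the $y_i$ and finitely many nilpotent elements. So $\widehat R/(y_1,\dots,y_{2r})$ is finite-dimensional, and the dimensions above are bounded independently of $d$.

Since $J$ is graded and $\mathcal F^dU$ eventually misses each weight space, $\dim U/J<\infty$. This proves Theorem D. ∎

## 5. Cylinder functionals on $C_2$-cofinite algebras

The algebra $W$ may have negative or fractional weights, and we have not given it a conformal vector. So the following result is not a consequence of (2.1). Its proof adapts Zhu's trace recursion [Z] and the idea of Dong, Li and Mason [DLM2] that traces force twisted sectors to exist.

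**Proposition 5.1.** *Every nonzero grading-restricted $C_2$-cofinite vertex algebra $W$ has a nonzero cylinder functional.*

*Proof.* Let $H$ be the grading operator, with eigenvalues in $\frac1m\mathbb Z$, and put $p=q^{1/m}$. Fix a finite-dimensional graded complement $E$ to $C_2(W)$.

**A trace identity.** Define
$$Z(v)=\operatorname{tr}_WY(v,1)q^H\in\mathbb C((p)).$$
Here and below, only the weight-preserving part of an operator contributes to a trace. Clearly $Z(\mathbf 1)\ne0$.

Let $a\in W_\alpha$ and let $b$ be homogeneous. Put $\kappa=\lfloor\alpha\rfloor-1$ and $\theta=\alpha-\lfloor\alpha\rfloor\in[0,1)$. For a Laurent series $g$ in $z-1$, write
$$\langle g\rangle=\operatorname{Res}_{z=1}g(z)Y(a,z-1)b .$$
Set
$$T_n=\operatorname{tr}a_{(n)}Y(b,1)q^H,\qquad T_n'=\operatorname{tr}Y(b,1)a_{(n)}q^H .$$
Cyclicity of the trace gives $T_n=q^{\alpha-n-1}T'_n$. The Borcherds identity gives
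$$Z\langle z^n\rangle=T_n-T_n',\qquad
Z\Big\langle\frac{z^{\kappa+1}}{(z-1)^2}\Big\rangle=\sum_{j\ge1}j\,(T_{\kappa-j}-T'_{\kappa+j}).$$
For $j\ge1$, the first two relations imply
$$T_{\kappa-j}=-\frac{q^{j+\theta}}{1-q^{j+\theta}}Z\langle z^{\kappa-j}\rangle,\qquad
T'_{\kappa+j}=\frac{q^{j-\theta}}{1-q^{j-\theta}}Z\langle z^{\kappa+j}\rangle .$$
Substituting in the third gives $Z\langle P_\alpha\rangle=0$, where
$$
\begin{aligned}
P_\alpha(z,q)&=z^\kappa\left[\frac z{(z-1)^2}+\sum_{j\ge1}j\left(\frac{q^{j-\theta}z^j}{1-q^{j-\theta}}+\frac{q^{j+\theta}z^{-j}}{1-q^{j+\theta}}\right)\right]\\
&=z^\kappa\sum_{n\in\mathbb Z}q^{-n\theta}\frac{q^nz}{(1-q^nz)^2}.
\end{aligned}\tag{5.1}
$$
The Laurent coefficients of $P_\alpha$ at $z=1$ lie in the ring $\mathcal O$ of holomorphic functions on the disc $|p|<1$. Write $a\diamond_qb=\langle P_\alpha\rangle$. Then
$$a\diamond_qb=a_{(-2)}b+\text{terms of lower weight}.\tag{5.2}$$

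**Specializing $q$.** Let $Q$ be the quotient of $\mathcal O\otimes W$ by the $\mathcal O$-span of all $a\diamond_qb$. By (5.2) and induction on weight, $E$ generates $Q$.

Suppose the fibre of $Q$ at some point $p_0$ vanished. By Nakayama's lemma, some $g\in\mathcal O$ with $g(p_0)=1$ would annihilate $Q$. This is impossible, because $Z$ induces an $\mathcal O$-linear map $Q\to\mathbb C((p))$ with $Z(\mathbf 1)\ne0$.

Thus, for each $\tau>0$, there is a nonzero functional $\chi_\tau$ on $W$ killing all $a\diamond_qb$ at $q=e^{-\tau}$.

**The limit $\tau\to0$.** We have $c^HY(a,u)b=Y(c^Ha,cu)c^Hb$. Hence $\psi_\tau=\chi_\tau\circ\tau^H$ kills
$$\operatorname{Res}_u\tau^2P_\alpha(1+\tau u,e^{-\tau})Y(a,u)b=a_{(-2)}b+\sum_{n\ge-1}k_{\alpha,n}(\tau)\,a_{(n)}b .\tag{5.3}$$
Write $1+\tau u=e^{\tau s}$. On $|u|\le\frac14$, we have $s\to u$ uniformly as $\tau\to0$. By (5.1), the kernel in (5.3) equals
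$$e^{\kappa\tau s}\sum_{n\in\mathbb Z}\frac{\tau^2e^{\tau n\theta}}{4\sinh^2(\tau(s-n)/2)} .$$

Since $\theta<1$, the function $\xi^2e^{\theta\xi}/\sinh^2(\xi/2)$ is bounded for $\xi>0$. Also $|\sinh w|\ge|\sinh\operatorname{Re}w|$. So, for small $\tau$, the terms with $n\ne0$ are bounded by $C/n^2$, uniformly in $u$ and $\tau$. The kernel therefore converges uniformly on $|u|=\frac14$ to
$$\sum_{n\in\mathbb Z}\frac1{(u-n)^2}=\frac{\pi^2}{\sin^2\pi u}=(2\pi i)^2K(2\pi iu).$$
In particular, each coefficient $k_{\alpha,n}(\tau)$ converges to the corresponding coefficient of this function.

By (5.3) and induction on weight, $\psi_\tau$ is determined by its restriction to $E$. Normalize this restriction to have norm one, and choose a sequence $\tau\to0$ along which it converges. The same induction shows that $\psi_\tau(v)$ converges along this sequence for every $v\in W$.

The limit $\psi$ is nonzero and kills all $\operatorname{Res}_uK(2\pi iu)Y(a,u)b$. For any choice of $\log(2\pi i)$, the functional $\psi\circ(2\pi i)^{-H}$ is a nonzero cylinder functional. ∎

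## 6. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* Let $x$ be a symplectic point, and let $U=S_r\otimes W$ be as in Theorem D. By Lemmas 2.2 and 2.3 and Proposition 5.1, $U$ has a nonzero cylinder functional $\psi$. Let $\nu_0$ be the least weight with $\psi(U_{\nu_0})\ne0$.

For $v\in V$, let $v_\nu\in U_\nu$ be the components of its image in $\widehat V_x$. Define
$$\Psi(v)=\sum_\nu t^{\nu-\nu_0}\psi(v_\nu)\in\mathbb C[[t^{1/m}]],$$
and extend $\Psi$ linearly over $\mathbb C[t^{\pm1/m}]$. Its constant term $\Psi_0(v)=\psi(v_{\nu_0})$ is nonzero by density. It kills $\mathcal F^d$ for large $d$ by continuity.

For $a,b\in V$, put $a\circ_tb=\sum_{n\ge-2}K_nt^{n+2}a_{(n)}b$. Since $(a_\nu)_{(n)}b_{\nu'}$ has weight $\nu+\nu'-n-1$,
$$\Psi(a\circ_tb)=\sum_{\nu,\nu'}t^{\nu+\nu'+1-\nu_0}\,\psi(a_\nu\circ b_{\nu'})=0 .\tag{6.1}$$
The rearrangement is valid because only finitely many triples $(\nu,\nu',n)$ contribute to each power of $t$. The constant term of (6.1) shows that $\Psi_0$ kills $C_2(V)$. So $\Psi_0$ is a functional on $R_V$.

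Suppose $f\in V_\Delta$ represents an element of $\ker\eta_V$. Then $f$ is the highest-weight component of an element of $O(V)$. By (2.1), there are $L_0$-homogeneous $a^i,b^i$ with
$$f+\sum_{\Delta'<\Delta}f^{\Delta'}=\sum_ia^i\circ b^i,\qquad f^{\Delta'}\in V_{\Delta'} .$$
Applying $t^{\Delta-L_0}$ gives
$$f+\sum_{\Delta'<\Delta}t^{\Delta-\Delta'}f^{\Delta'}=\sum_it^{\Delta-\Delta_{a^i}-\Delta_{b^i}-1}\,a^i\circ_tb^i .$$
Apply $\Psi$ and take the constant term. By (6.1), $\Psi_0(f)=0$.

Thus the nonzero functional $\Psi_0$ kills the ideal $\ker\eta_V+\bar{\mathfrak m}^{2d}$ for large $d$. This ideal is therefore proper, so $\ker\eta_V\subset\bar{\mathfrak m}$. That is, $x\in X_V^A$. The last assertion follows because $X_V^A$ is closed. ∎

*Proof of Corollary C.* The implications (1)⇒(2)⇒(3) are clear.

Suppose (1) fails. By Theorem A, $\operatorname{gr}A(V)$ has positive Krull dimension, so $A(V)$ contains a transcendental element $a$. We use Amitsur's counting argument.

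Left inverses of elements $a-c$, for distinct $c\in\mathbb C$, are linearly independent. Indeed, multiplying a dependence on the right by $\prod_c(a-c)$ would give a polynomial equation for $a$. Since $A(V)$ has countable dimension, $a-c$ has no left inverse for uncountably many $c$.

Each such $c$ is an eigenvalue of $a$ on some simple module. A simple module has countable dimension, so it accounts for only countably many eigenvalues. Hence (3) fails.

Finally, a rational vertex operator algebra satisfies (2) by [DLM1]. ∎

## 7. Proof of Theorem B

Write $V=V^k(\mathfrak g)/J$, and identify $X_V$ with a subvariety of $\mathfrak g$ using the invariant form.

Let $C$ be an irreducible component of $X_V$. Take $x\in C$, with Jordan decomposition $x=s+n$, such that $x$ lies on no other component and $\dim\mathfrak g^s$ is minimal on $C$. Such points form a dense open subset, since $\dim\mathfrak g^s$ is the multiplicity of zero in the characteristic polynomial of $\operatorname{ad}x$. It suffices to prove $x\in X_V^A$.

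Write $\mathfrak l=\mathfrak g^s=\mathfrak z\oplus\mathfrak l'$, where $\mathfrak z$ is the centre and $\mathfrak l'=[\mathfrak l,\mathfrak l]$. Choose a parabolic subalgebra $\mathfrak p=\mathfrak l\oplus\mathfrak u$. Let $\mathfrak u_-$ be the opposite nilradical and $G_-$ its unipotent group.

We use the parabolic Wakimoto homomorphism [F, §6.3]. It is a weight-preserving homomorphism
$$w:V^k(\mathfrak g)\to B=F\otimes V^{k'}(\mathfrak l')$$
with the following properties.

- The algebra $F$ is the $\beta\gamma$ system of $G_-$, with weights $1$ and $0$, tensored with the Heisenberg algebra of $\mathfrak z$ at the nondegenerate level $(k+h^\vee)(\cdot,\cdot)$.
- The level $k'$ is noncritical on every simple factor of $\mathfrak l'$.
- Under the identifications $X_F=G_-\times\mathfrak u\times\mathfrak z$ and $X_B=G_-\times\mathfrak p$, the induced map of associated varieties is the moment map $\Phi(g,y)=\operatorname{Ad}(g)y$.

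If $s=0$, we take $F=\mathbb C$ and $w=\mathrm{id}$.

Adamović, Dai and Sun [ADS] related such homomorphisms to semisimple points of $X_{L_k(\mathfrak g)}$. Step 1 treats points that need not be semisimple.

**Step 1. The map descends to $V$.** Put $\tilde x=(1,x)\in X_B$. The differential of $\Phi$ at $\tilde x$ is
$$\mathfrak u_-\oplus\mathfrak p\to\mathfrak g,\qquad(\xi,y)\mapsto[\xi,x]+y .$$
It is bijective because $\operatorname{ad}x$ is invertible on $\mathfrak u_-$.

Filter $V^k(\mathfrak g)$ at $x$ and $B$ at $\tilde x$, as in Section 3. Then $w$ is filtered and is bijective on the spaces $\mathfrak t$. By Lemma 3.1 it is surjective on associated graded algebras, so it has dense image.

By density and (3.1), the closure
$$I=\bigcap_d\big(w(J)+\mathcal F^dB\big)$$
is an ideal of $B$. Since $x\in X_V$, evaluation at $\tilde x$ kills $w(J)$, and hence kills $I$.

By Lemma 2.1(b), $B/I=F\otimes V'$ for a quotient $V'$ of $V^{k'}(\mathfrak l')$. We obtain a weight-preserving homomorphism
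$$V\to F\otimes V',\qquad\text{with}\quad n\in X_{V'}\quad\text{and}\quad s+X_{V'}\subset X_V .\tag{7.1}$$

**Step 2. The point $n$ lies in $X_{V'}^A$.** For $y$ in a Zariski neighbourhood of $n$ in $X_{V'}$, the point $s+y$ lies in $C$, and $\operatorname{ad}(s+y)$ is invertible on $\mathfrak u\oplus\mathfrak u_-$. By minimality of $\dim\mathfrak g^s$, the generalized kernel of $\operatorname{ad}(s+y)$ is then all of $\mathfrak l$. So $y$ is nilpotent.

There are finitely many nilpotent orbits. Hence any component of $X_{V'}$ through $n$ is a nilpotent orbit closure, and its general point is a symplectic point of $X_{V'}$. The algebra $V'$ is conformal by the Sugawara construction. Theorem A and the closedness of $X^A_{V'}$ give $n\in X^A_{V'}$.

**Step 3. Conclusion.** The algebra $A(F)$ is a Weyl algebra tensored with a polynomial ring, and $\eta_F$ is bijective. The canonical isomorphism $A(F\otimes V')\cong A(F)\otimes A(V')$ [DMZ] respects the filtrations. Hence
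$$\tilde x\in X_F\times X^A_{V'}=X^A_{F\otimes V'} .$$
The homomorphism (7.1) induces a filtered map of Zhu algebras compatible with $\eta$. Therefore $x=\Phi(\tilde x)\in X_V^A$. This proves $X_V^A=X_V$.

Finally, let $\mathcal S_f$ be the Slodowy slice at a nilpotent element $f$. Arakawa proved that $X_{H^0_f(V)}=X_V\cap\mathcal S_f$ [A2]. He also proved that $A(H_f^0(V))\cong H_f^0(A(V))$, and that the latter has variety $X_V^A\cap\mathcal S_f$ [A1]. The assertion for $H_f^0(V)$ follows. ∎
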